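\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{remark}[theorem]{\it Remark}

\def\F{\mathbb{F}}
\def\Z{\mathbb{Z}}
\def\OO{\mathcal{O}}
\def\AA{\mathcal{A}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\girth}{girth}
\DeclareMathOperator{\Prob}{Prob}

\title{Non-free divisors in representation varieties \\ and the girth of random Cayley graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be $PSL_2(\F_p)$ or $PGL_2(\F_p)$, and form the Cayley graph of degree $d = p^{o(1)}$ on $d/2$ random elements of $G$. We show that its girth is $(\frac23 + O(1/\log d) + o(1))\log_{d-1}|G|$ with probability tending to $1$. This determines the girth asymptotically in large degree, where it doubles the lower bound of Gamburd, Hoory, Shahshahani, Shalev and Vir\'ag. The proof counts the divisors in the representation variety of a free group along which a short word becomes trivial.
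\end{abstract}

\maketitle

\section{Introduction}

We study the shortest relation satisfied by independent, uniformly random elements $g_1, \ldots, g_r$ of the group $G = PSL_2(\F_p)$ or $PGL_2(\F_p)$. We write $d = 2r$ for the degree of the associated Cayley graph. Its girth, $\girth(\vec g)$, is the least length of a nontrivial reduced word $w$ in the free group $F_r$ with $w(g_1, \ldots, g_r) = 1$. Our main result determines this number to leading order when $d$ is large.

\begin{theorem}\label{main}
There is an absolute constant $C$ with the following property. Let $p \to \infty$ through the primes, let $r = r(p) \geq 4$, and let $G$ be $PSL_2(\F_p)$ or $PGL_2(\F_p)$. With probability tending to $1$,
\begin{equation}
\frac{2\log p}{\log (Cd)} - C \ \leq \ \girth(\vec g) \ \leq \ \frac{2 \log p + 5\log\log p}{\log(d-5)} + 8.
\end{equation}
The lower bound also holds for $G = SL_2(\F_p)$.
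\end{theorem}

Since $\log|G| = 3\log p + O(1)$, we obtain the following.

\begin{corollary}\label{twothirds}
If $G$ is $PSL_2(\F_p)$ or $PGL_2(\F_p)$, $d \geq 8$ and $\log d = o(\log p)$, then with probability tending to $1$,
\begin{equation}
\girth(\vec g) = \Big(\frac23 + O\Big(\frac{1}{\log d}\Big) + o(1)\Big)\log_{d-1}|G|.
\end{equation}
In particular, $\girth(\vec g)/\log_{d-1}|G|$ converges to $\frac23$ in probability if $d \to \infty$, however slowly.
\end{corollary}

The problem of finding the girth of these graphs goes back to Gamburd, Hoory, Shahshahani, Shalev and Vir\'ag. They prove the lower bound $(\frac13 - o(1))\log_{d-1}|G|$ for $SL_2(\F_p)$ and $PGL_2(\F_p)$ in each fixed degree (\cite{GHSSV}, Theorem 8), and Bourgain and Gamburd \cite{BG} use this to show that the graphs are expanders. We know of no published improvement of the constant $\frac13$. Later work on random girth treats other families, such as the classical groups of large rank \cite{LS} and the symmetric groups \cite{E}. Explicit generators with large girth were found by Margulis \cite{Mar} and by Lubotzky, Phillips and Sarnak \cite{LPS}. For $PSL_2(\F_p)$ the lower bound proved in \cite{LPS} has the constant $\frac23$, so in large degree random generators achieve it as well.

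The constant $\frac13$ comes from a union bound: a word of length $L$ is trivial with probability $O(L/p)$, and there are about $(d-1)^L$ words. The estimate for a single word cannot be improved much, because $w = 1$ can hold along a divisor in the representation variety. For example, $v^2$ is scalar wherever $\tr v = 0$. These involutions produce the upper bound in Theorem \ref{main}. For the lower bound we show that there are not many more divisors than the involutions account for.

Let $\Bbbk$ be an algebraically closed field. A \emph{relation} of a prime divisor $D \subset GL_2(\Bbbk)^r$ is a nontrivial word which takes only scalar values on $D$. We call $D$ \emph{non-free} if it has a relation. A word is a \emph{minimal relation} if it is a relation of least length for some non-free divisor.

\begin{theorem}\label{count}
There is an absolute constant $C$ with the following property. Let $r \geq 2$, and suppose that the characteristic of $\Bbbk$ is $0$ or greater than $\ell$. Then at most $r^C(Cr)^{\ell/2}$ words of length $\ell$ in $F_r$ are minimal relations.
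\end{theorem}

\noindent
The exponent $\ell/2$ is optimal, see Remark \ref{sharp}.

To prove Theorem \ref{count} we let one rarely occurring generator vary along a line, and we send the other generators to infinity, where they become matrices of rank $1$. The leading term of $\tr w$ is then a product of polynomials, one for each turn of $w$. This kind of degeneration goes back to Culler and Shalen \cite{CS}, and the nonvanishing leading terms of trace functions on free groups appear in Manon's work on compactifications of character varieties (\cite{Man}, Section 8.5). We need the whole expansion at a root, and not just its first term. We find that the product structure survives every step of the Newton--Puiseux algorithm, and that the algorithm reads the letters of $w$ a few at a time. Where $w$ is scalar the root is multiple, so at each step two roots are forced to agree. This coincidence determines half of the letters being read.

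\subsection{Remarks, Questions, and Conjectures}

Our constant $C$ is large. Theorem \ref{main} improves on \cite{GHSSV} for every degree beyond an absolute bound, but not for small degrees such as $d = 4$. For fixed $d$ it leaves an error of $O(1/\log d)$ in the leading constant. We expect that this error is absent.

\begin{conjecture}
For each fixed even $d \geq 4$ and $G = PSL_2(\F_p)$, the ratio $\girth(\vec g)/\log_{d-1}|G|$ converges to $\frac23$ in probability.
\end{conjecture}

Our upper bound does not apply to $SL_2(\F_p)$, where a matrix of trace $0$ has square $-1$. It would be interesting to know whether the constant for that group is $1$. This would require a count of components of codimension $2$ as well. For a survey of the geometry of word varieties, see \cite{BrG}.

\subsection{Outline of the paper}

In Section \ref{chainsection} we introduce chains of matrices and an operation which contracts them towards a root. Section \ref{wordsection} attaches a chain to a word. In Section \ref{countsection} we count the words whose chains have a root, and in Section \ref{divisorsection} we deduce Theorem \ref{count}. Theorem \ref{main} is proved in Section \ref{girthsection}. Throughout, $C, C_0, C_1, \ldots$ are absolute constants, and $C$ may change from line to line.

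\tableofcontents

\section{Chains and contractions}\label{chainsection}

In this section $K$ is an algebraically closed field with a nontrivial non-Archimedean absolute value, valuation ring $\OO$, and residue field $\kappa$. A bar denotes reduction to $\kappa$. We write $\Delta(\sigma)$ for the diagonal matrix with entries $1, \sigma$, and we call the upper left entry of a matrix its \emph{corner}.

\subsection{Chains and their roots}

\begin{definition}\label{chain}
A chain is a cyclic sequence $\sigma_1, \gamma_1, \ldots, \sigma_h, \gamma_h$ with $h \geq 1$, consisting of the following data.
\begin{enumerate}
\item Edges $\sigma_j \in K$ with $0 < |\sigma_j| < 1$.
\item Junctions $\gamma_j \in GL_2(\OO[t])$, such that the corner $\varphi_j \in \kappa[t]$ of $\bar\gamma_j$ is nonzero, and every entry of $\bar\gamma_j$ has degree at most $\deg \varphi_j$.
\end{enumerate}
The degree of $\gamma_j$ is $\deg\varphi_j$, and the degree of the chain is $\sum \deg\varphi_j$. A root of the chain is an element $t_0 \in \OO$ at which the product
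\begin{equation}
\Pi(t) = \Delta(\sigma_1)\gamma_1(t)\cdots\Delta(\sigma_h)\gamma_h(t)
\end{equation}
is a scalar matrix.
\end{definition}

Indices are read modulo $h$, so the edge $\sigma_j$ lies between $\gamma_{j-1}$ and $\gamma_j$. The units of $\OO[t]$ are constants, so $\det \Pi$ is a nonzero constant of absolute value less than $1$. Each $\Delta(\sigma_j)$ reduces to $\Delta(0)$, and therefore
\begin{equation}\label{leading}
\overline{\tr \Pi} = \varphi_1\cdots\varphi_h.
\end{equation}

For a root $t_0$ we put $\theta = \bar t_0$, and we let $\mu_j$ be the order of vanishing of $\varphi_j$ at $\theta$. A junction is \emph{active} if $\mu_j > 0$. The \emph{loss} of the chain at $t_0$ is
\begin{equation}
\delta = \sum_j (\deg\varphi_j - \mu_j).
\end{equation}

\begin{lemma}\label{double}
At a root of a chain we have $\sum \mu_j \geq 2$.
\end{lemma}

\begin{proof}
Write $\Pi(t_0) = \lambda I$, so that $0 < |\lambda| < 1$. The derivative of the constant $\det\Pi$ at $t_0$ equals $\lambda \tr\Pi'(t_0)$, hence $\tr\Pi'(t_0) = 0$. It follows that $(t-t_0)^2$ divides $\tr\Pi - 2\lambda$ in $\OO[t]$. Now reduce, and apply Equation \ref{leading}.
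\end{proof}

\subsection{Contraction}\label{contraction}

Fix a well-ordering of $K$, to be used for making choices, and consider a chain with a root $t_0$. By Gauss's lemma, the corner of $\gamma_j$ factors as
\begin{equation}\label{factor}
A_j(t)\prod_{\zeta \in Z_j}(t - \zeta),
\end{equation}
where $Z_j$ is a multiset of $\mu_j$ elements of $\OO$ which reduce to $\theta$, and $A_j \in \OO[t]$ has $\bar A_j(\theta) \neq 0$. The union $Z$ of the $Z_j$ is nonempty by Lemma \ref{double}. Let $c$ be its least element. Let $\rho$ be the largest of the numbers
\begin{equation}\label{radius}
|\zeta - c| \ \ (\zeta \in Z), \qquad\quad |\sigma_j|^{1/(\mu_{j-1} + \mu_j)} \ \ (\mu_{j-1} + \mu_j > 0).
\end{equation}
Then $0 < \rho < 1$. We let $\epsilon$ be the least element of $K$ with $|\epsilon| = \rho$, and define
\begin{equation}\label{star}
\begin{gathered}
\sigma_j^* = \epsilon^{-\mu_{j-1} - \mu_j}\sigma_j, \qquad t_0^* = (t_0 - c)/\epsilon,\\
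\gamma_j^*(t) = \epsilon^{-\mu_j}\Delta(\epsilon^{\mu_j})\,\gamma_j(c + \epsilon t)\,\Delta(\epsilon^{\mu_j}).
\end{gathered}
\end{equation}

\begin{lemma}\label{rescale}
The following hold.
\begin{enumerate}
\item We have $0 < |\sigma_j^*| \leq 1$ and $\gamma_j^* \in GL_2(\OO[t])$. The corner of $\bar\gamma_j^*$ is a nonzero polynomial of degree $\mu_j$, and its other entries are constant.
\item The product $\prod \Delta(\sigma_j^*)\gamma_j^*(t)$ is scalar at $t_0^*$.
\item We have $t_0^* \in \OO$.
\end{enumerate}
\end{lemma}

\begin{proof}
The bound on $\sigma_j^*$ follows from the definition of $\rho$. The matrix $\gamma_j^*$ is obtained from $\gamma_j(c + \epsilon t)$ by dividing the corner by $\epsilon^{\mu_j}$ and multiplying the opposite entry by $\epsilon^{\mu_j}$. This preserves the determinant, and the three entries other than the corner are integral with constant reductions. By Equation \ref{factor}, the corner is integral with reduction
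\begin{equation}\label{newcorner}
\bar A_j(\theta)\prod_{\zeta \in Z_j}\Big(t - \overline{(\zeta - c)/\epsilon}\Big).
\end{equation}
This proves (1). The product in (2) is a scalar multiple of a conjugate of $\Pi(c + \epsilon t)$, which proves (2).

Suppose that (3) fails, so that $\rho < |t_0 - c| < 1$. Apply the formulas in Equation \ref{star} with $t_0 - c$ in place of $\epsilon$. The arguments above still apply, and now every $|\sigma_j^*|$ is less than $1$. We obtain a chain which has $1$ as a root. By Equation \ref{newcorner} its reduced corners are monomials, so none of them vanishes at $1$. This contradicts Lemma \ref{double}.
\end{proof}

Suppose that $|\sigma_j^*| < 1$ for at least one $j$. We \emph{delete} the edges with $|\sigma_j^*| = 1$, by replacing each maximal block of junctions joined by such edges with its product
\begin{equation}\label{block}
\gamma_i^*\,\Delta(\sigma_{i+1}^*)\,\gamma_{i+1}^*\cdots\Delta(\sigma_j^*)\,\gamma_j^*.
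\end{equation}
We call the resulting cyclic sequence the \emph{contraction} of the chain at $t_0$. One can picture an edge as a segment of length $-\log|\sigma_j|$. Contraction then folds together the two segments at each active junction, in the manner of Stallings \cite{St}.

\begin{proposition}\label{contract}
The contraction is a chain with root $t_0^*$, and the junction in Equation \ref{block} has degree $\mu_i + \cdots + \mu_j$. In particular, contraction lowers the degree of a chain by its loss. If no edge is deleted, then the contraction has positive loss at $t_0^*$.
\end{proposition}

\begin{proof}
By Lemma \ref{rescale}, every entry in the reduction of Equation \ref{block} has degree at most $\mu_i + \cdots + \mu_j$. Expand its corner as a sum over the choices of an index $1$ or $2$ at each deleted edge. The term with all indices equal to $1$ is the product of the corners, so it is nonzero of degree $\mu_i + \cdots + \mu_j$. Each deleted edge is adjacent to an active junction, since otherwise $\sigma_j^* = \sigma_j$. Any other term therefore uses an entry of an active junction which is not its corner, and has smaller degree. This verifies Definition \ref{chain} and gives the degrees. Lemma \ref{rescale} shows that $t_0^*$ is a root.

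If no edge is deleted, then $\rho = |\zeta - c|$ for some $\zeta \in Z$. By Equation \ref{newcorner}, the product of the new reduced corners vanishes both at $0$ and at a nonzero point. The loss is therefore positive.
\end{proof}

\section{The chain of a word}\label{wordsection}

In this section we construct a chain from a word in generic matrices. We also prove a counting lemma which expresses their genericity.

\subsection{Generic matrices at infinity}

Fix $R \geq 2$. Let $\AA$ be an alphabet of $R$ letters and their inverses, and put $N = |\AA| = 2R$. Let $P_1, Q_1, \ldots, P_R, Q_R$ be $2\times 2$ matrices of independent indeterminates, and let $\Bbbk_1$ be the field which their entries generate over $\Bbbk$. From now on $K$ is an algebraic closure of $\Bbbk_1((s))$, with the $s$-adic absolute value. We assign the matrix $a_i = P_i\Delta(s)Q_i$ to the $i$-th letter, and $s a_i^{-1}$ to its inverse. The entries of $a_1, \ldots, a_R$ are algebraically independent over $\Bbbk$.

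If $J$ is the matrix which exchanges the standard basis vectors $v_1, v_2$, then $s a_i^{-1} = (Q_i^{-1}J)\Delta(s)(JP_i^{-1})$. The matrix of every $e \in \AA$ thus has the form
\begin{equation}
a_e = P_e\Delta(s)Q_e, \qquad P_e, Q_e \in GL_2(\Bbbk_1).
\end{equation}
Let $x_e \in \mathbb{P}^1(\kappa)$ be the line spanned by the first column of $P_e$. These lines are the $[P_iv_1]$ and the $[Q_i^{-1}v_2]$. We identify $[y_1 : y_2]$ with $y_1/y_2$. The following properties are immediate.

\begin{enumerate}
\item The $N$ points $x_e$ are finite, and algebraically independent over $\Bbbk$.
\item The kernel of the first row of $Q_e$ is the line $x_{e^{-1}}$.
\end{enumerate}

\subsection{Degenerate words}

Let $u(t) = \left[\begin{smallmatrix} 1 & t\\ 0 & 1\end{smallmatrix}\right]$. A \emph{pattern} of length $n$ and weight $m$ is a sequence $\eta \in \{0, 1, -1\}^n$ with $m$ nonzero entries.

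\begin{definition}
A cyclically reduced word $e_1\cdots e_n$ in the alphabet $\AA$ is degenerate for the pattern $\eta$ if the matrix
\begin{equation}
W(t) = a_{e_1}u(t)^{\eta_1}\cdots a_{e_n}u(t)^{\eta_n}
\end{equation}
is scalar at some $t_0 \in K$.
\end{definition}

\begin{lemma}\label{wordchain}
For any cyclically reduced word $e_1 \cdots e_n$, the edges $\sigma_i = s$ and the junctions $\gamma_i = Q_{e_i}u(t)^{\eta_i}P_{e_{i+1}}$ form a chain, in which $\gamma_i$ has degree $|\eta_i|$. If $W(t_0)$ is scalar for some $t_0 \in K$, then $m > 0$ and $t_0$ is a root of this chain.
\end{lemma}

\begin{proof}
The corner of $\gamma_i$ is $(Q_{e_i}P_{e_{i+1}})_{11} + \eta_i t\,(Q_{e_i})_{11}(P_{e_{i+1}})_{21}$. The constant term is nonzero because $e_{i+1} \neq e_i^{-1}$. The two matrix entries in the second term are nonzero because the $x_e$ are finite. This proves the first statement.

The product $\Pi$ is conjugate to $W$. If it is scalar at $t_0$, then $(\tr\Pi(t_0))^2 = 4\det\Pi$ has absolute value less than $1$. The polynomial $\tr\Pi(t) - \tr\Pi(t_0) \in \OO[t]$ has degree at most $m$, and by Equation \ref{leading} its reduction is nonzero of degree $m$. Its leading coefficient is therefore a unit. As it vanishes at $t_0$, we get $m > 0$ and $t_0 \in \OO$.
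\end{proof}

\noindent
The case $m = 0$ recovers the fact that no nontrivial word is scalar on generic matrices.

\subsection{Coincidences among generic points}

\begin{lemma}\label{sums}
Let $\nu \leq 4$, let $M_1, \ldots, M_\nu$ be M\"obius transformations over $\kappa$, and let $b \in \kappa$. The equation
\begin{equation}
M_1(y_1) + \cdots + M_\nu(y_\nu) = b
\end{equation}
has at most $C_0N^{\nu/2}$ solutions with all $y_i$ in $X = \{x_e \mid e \in \AA\}$ and all terms finite.
\end{lemma}

\begin{proof}
The coefficients of the $M_i$ generate a field $E$ of transcendence degree at most $16$ over $\Bbbk$. There is therefore a subset $X_0 \subset X$ which is algebraically independent over $E$, with $|X \setminus X_0| \leq 16$. Sort the solutions according to the set $I = \{i \mid y_i \in X_0\}$ and the values $y_i$ for $i \notin I$. There are at most $17^4$ classes.

Fix a solution $y^0$ in a class. For every solution $y$ in the same class, $\sum_{i \in I}M_i(y_i) = \sum_{i \in I}M_i(y_i^0)$ is an identity in the rational function field $E(X_0)$. If a variable occurred exactly once on the left and not at all on the right, then only the left side would depend on it. So each $y_i$ with $i \in I$ either equals one of the $y_j^0$, or equals $y_j$ for another $j \in I$. At most $|I|/2$ values can then be chosen freely, and the class has at most $8^4N^{|I|/2}$ elements.
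\end{proof}

\section{Counting degenerate words}\label{countsection}

This section contains the main estimate of the paper.

\begin{proposition}\label{degenerate}
Let $\eta$ be a pattern of length $n$ and weight $m$, and suppose that the characteristic of $\Bbbk$ is $0$ or greater than $m$. Then at most $C^nN^{n/2 + 6m}$ words are degenerate for $\eta$.
\end{proposition}

We encode each degenerate word by a record, and then we count the records.

\subsection{The record of a word}\label{record}

Fix $\eta$. For each degenerate word choose a root of its chain, using Lemma \ref{wordchain}. We will contract this chain repeatedly. The edges of each chain which arises correspond to a subset of the positions $1, \ldots, n$ in the word. A position is \emph{hidden} until its letter has been written in the record. Initially the record is empty. A \emph{step} consists of the following.

\begin{enumerate}
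\item Call a hidden position \emph{new} if its edge is adjacent to a junction of positive degree. Write down the letters at the new positions, together with the reduction $\theta$ of the current root.
\item If no hidden position remains, stop. Otherwise, replace the chain by its contraction and the root $t_0$ by $t_0^*$.
\end{enumerate}

After (1), the edge at a hidden position is adjacent only to junctions of degree $0$, which are not active. Such an edge keeps the value $s$ and is not deleted. In particular, the contraction in (2) is defined.

By Proposition \ref{contract}, the losses at the successive steps have sum at most $m$. Each contraction either deletes an edge or is followed by a step with positive loss. The procedure therefore stops after at most $n + m + 1$ steps. The complete record determines the word.

We say that a quantity is \emph{known} at a given moment if it is determined by $\eta$ and by what has been written so far.

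\begin{lemma}\label{known}
At the start of each step the following are known: the hidden positions, the positions and values of the edges, and the degrees of the junctions. Furthermore, the junction between consecutive edges at positions $i$ and $i'$ has the form
\begin{equation}\label{shape}
Q\,\gamma^\circ\,P,
\end{equation}
where $\gamma^\circ \in GL_2(\OO[t])$ is known. Here $Q = Q_{e_i}$ if $i$ is hidden and $Q = I$ otherwise, while $P = P_{e_{i'}}$ if $i'$ is hidden and $P = I$ otherwise.
\end{lemma}

\begin{proof}
For the first step this is Lemma \ref{wordchain}. Suppose that it holds at the start of some step. The new positions are known. Once their letters are written, we absorb the corresponding factors $Q$ and $P$ into the matrices $\gamma^\circ$. Every junction of positive degree is now known, and so is $\theta$. Hence the $\mu_j$, the multiset $Z$, and the elements $c$, $\epsilon$ and $\sigma_j^*$ of Subsection \ref{contraction} are known.

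An active junction is known, and so is the matrix $\gamma_j^*$ derived from it. For any other junction we have $\gamma_j^*(t) = \gamma_j(c + \epsilon t)$, which preserves the form of Equation \ref{shape}. Deleted edges are not at hidden positions, so unknown factors can occur in Equation \ref{block} only at its two ends. The new degrees are known by Proposition \ref{contract}.
\end{proof}

At a given step, let $\tau$ be the number of new positions whose edge meets a junction of positive degree at both of its ends. Let $\nu$ be the number of the other new positions. Both numbers are known at the start of the step.

\begin{lemma}\label{budget}
Summing over all steps, we have $\sum \nu \leq n$ and $\sum \tau \leq m$.
\end{lemma}

\begin{proof}
A position is new only once, which gives the first bound. The $m$ original junctions with $\eta_i \neq 0$ cut the cycle of positions into $m$ arcs. Every junction of positive degree is formed from a block of original junctions which includes one of these $m$, and no position inside the block is hidden. A position counted by $\tau$ is therefore the last hidden position in its arc.
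\end{proof}

\subsection{The number of choices at one step}

\begin{lemma}\label{onestep}
Fix the record up to the start of a step, and fix the loss $\delta$ at that step. Then there are at most $C_1^{\nu}N^{\nu/2 + \tau + 5\delta}$ possibilities for what is written in that step.
\end{lemma}

\begin{proof}
First choose the letters at the $\tau$ positions of the first kind, in at most $N^\tau$ ways, and absorb their factors into the matrices $\gamma^\circ$. In the rest of the proof we consider only junctions of positive degree. Each of the other $\nu$ new positions is adjacent to exactly one of them. Let $\nu_j \in \{0,1,2\}$ be the number adjacent to $\gamma_j$. We refer to their letters as the letters of $\gamma_j$. By Lemma \ref{known},
\begin{equation}\label{bilinear}
\varphi_j(t) = \xi_j\,\bar\gamma_j^\circ(t)\,y_j,
\end{equation}
where $\bar\gamma_j^\circ \in GL_2(\kappa[t])$ is known. The row $\xi_j$ is either known, or has kernel $x_{e^{-1}}$ for a letter $e$ of $\gamma_j$. The column $y_j$ is either known, or spans $x_f$ for a letter $f$ of $\gamma_j$.

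Call $\gamma_j$ \emph{full} if $\varphi_j$ is a constant multiple of a power of $t - \theta$. The letters of a full junction determine $\theta$. Conversely, suppose that $\theta$ is given and $\varphi_j(\theta) = 0$. As $\bar\gamma_j^\circ(\theta)$ is invertible, each of $\xi_j$ and $y_j$ determines the other up to a scalar. Therefore
\begin{equation}\label{half}
\text{given $\theta$, a full junction has at most $N^{\lfloor \nu_j/2\rfloor}$ choices of letters.}
\end{equation}

\emph{Case 1: $\delta \geq 1$.} At most $\delta$ junctions are not full. Specify which of the junctions with $\nu_j > 0$ are not full, in at most $2^\nu$ ways. Choose their letters, in at most $N^{2\delta}$ ways. If there is a full junction with $\nu_j > 0$, choose the letters of the first one in at most $N^2$ ways, which determines $\theta$. If there is none, then all the letters have been chosen, and $\theta$ is one of the at most $\delta + 1$ distinct roots of $\prod\varphi_j$. Now apply Equation \ref{half} to the remaining junctions. The total is at most
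\begin{equation}
2^\nu N^{2\delta}N^2(\delta+1)N^{\nu/2} \ \leq \ 2^\nu N^{\nu/2 + 5\delta}.
\end{equation}

In the other two cases $\delta = 0$, so every junction is full. If $\nu = 0$ there is just one possibility, so we assume $\nu \geq 1$. By Equation \ref{half}, it suffices to find one or two junctions, with $\nu'$ letters in all, whose letters can be chosen in at most $CN^{\nu'/2}$ ways.

\emph{Case 2: $\delta = 0$, and some $\gamma_j$ has degree $q \geq 2$.} There is nothing to prove if $\nu_j = 0$. Otherwise, by symmetry, we may suppose that $y_j$ comes from a letter $f$. Fix $\xi_j$, in at most $N^{\nu_j - 1}$ ways. As $f$ varies, the polynomials in Equation \ref{bilinear} lie in a vector space of dimension at most $2$. By the argument for Equation \ref{half}, different letters $f$ for which $\gamma_j$ is full give different values of $\theta$.

Since $2 \leq q \leq m$, both $q$ and $\binom q2$ are nonzero in $\kappa$. Three polynomials $(t-\theta)^q$ with distinct $\theta$ are therefore linearly independent, as one sees from their top three coefficients. This leaves at most $2$ choices for $f$, and at most $2N^{\nu_j - 1} \leq 2N^{\nu_j/2}$ choices for the letters of $\gamma_j$.

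\emph{Case 3: $\delta = 0$, and every junction has degree $1$.} By Lemma \ref{double} there are at least two junctions. For each of them, the entries of $\bar\gamma_j^\circ$ have degree at most $1$, and its determinant is constant. So $\bar\gamma_j^\circ(0)^{-1}\bar\gamma_j^\circ(t) = I + tT$ with $T$ nilpotent and nonzero. Hence $\bar\gamma_j^\circ(t) = B\,u(t)B'$ for known matrices $B, B' \in GL_2(\kappa)$. Write $\xi_jB = (\alpha_1, \alpha_2)$ and $B'y_j = (\beta_1, \beta_2)^T$. Then $\varphi_j = \alpha_1\beta_1 + \alpha_2\beta_2 + t\alpha_1\beta_2$, so that $\alpha_1\beta_2 \neq 0$ and
\begin{equation}
\theta = -\alpha_2/\alpha_1 - \beta_1/\beta_2.
\end{equation}
The first term is either known or a known M\"obius transformation of $x_{e^{-1}}$. The second is either known or a known M\"obius transformation of $x_f$. Equate the expressions for $\theta$ given by the first two junctions. This is an equation of the kind treated in Lemma \ref{sums}, with one unknown for each of their $\nu' \leq 4$ letters. It has at most $C_0N^{\nu'/2}$ solutions.
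\end{proof}

\begin{proof}[Proof of Proposition \ref{degenerate}]
Pad the sequence of losses with zeros to length $n + m + 1$. Its sum is at most $m \leq n$, so there are at most $2^{n + 2m + 1} \leq 16^n$ such sequences. Fix one of them. The partial records with these losses form a rooted tree, whose leaves are the complete records. Lemma \ref{onestep} bounds the number of children of each vertex. By induction on the height, the number of leaves is at most the largest product of these bounds along a path from the root to a leaf. By Lemma \ref{budget} and the inequality $\sum\delta \leq m$, each such product is at most $C_1^nN^{n/2 + m + 5m}$.
\end{proof}

\section{Non-free divisors}\label{divisorsection}

Now we show that every minimal relation gives a degenerate word, and we prove Theorem \ref{count}. We keep the hypotheses of that theorem.

For a reduced word $w$ of length $\ell$, replace each inverse by an adjugate. This gives a matrix $\tilde w$ whose entries are polynomials of degree at most $\ell$ on the affine space $M_2^r$ of $r$-tuples of matrices. Let $V_w \subset M_2^r$ be the zero set of
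\begin{equation}\label{three}
\tilde w_{12}, \qquad \tilde w_{21}, \qquad \tilde w_{11} - \tilde w_{22}.
\end{equation}
Its intersection with $GL_2^r$ is the locus where $w$ is scalar. If $w \neq 1$ then $V_w \neq M_2^r$, as we noted after Lemma \ref{wordchain}. The prime divisors with relation $w$ are therefore components of $V_w \cap GL_2^r$. Conjugates of relations are relations, so minimal relations are cyclically reduced.

\begin{lemma}\label{depends}
Let $w$ be a relation of least length $\ell$ for $D$, and let $z$ be a generator which occurs in $w$. Then $D$ is not stable under right multiplication of $z$ by $SL_2$.
\end{lemma}

\begin{proof}
Suppose that it is. The connected group of scalars acts on $z$ and preserves $V_w$, so it preserves the component $D$. Thus $z$ can be changed arbitrarily without leaving $D$. In particular $w$ is not a power of $z$, since $u(1)^{\pm\ell}$ is not scalar.

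Up to cyclic permutation we can therefore write $w = z^{n_1}c_1\cdots z^{n_h}c_h$. Here $0 < |n_i| \leq \ell$, and the $c_i$ are nontrivial words in the other generators. They are shorter than $w$, so there is a point of $D$ at which none of them is scalar. Choose a vector $v$ which is not an eigenvector of any $c_i$ at this point, and a row $\xi$ whose kernel is spanned by $v$. Substitute $z = I + t\,v\xi$. Then $\det w$ is constant, while the coefficient of $t^h$ in $\tr w$ is $\prod n_i\,\xi c_iv \neq 0$. This contradicts the identity $(\tr w)^2 = 4\det w$ on $D$.
\end{proof}

\begin{proposition}\label{rare}
Let $1 \leq m \leq \ell$. At most $C^\ell(2r+2)^{\ell/2 + 7m}$ minimal relations of length $\ell$ have exactly $m$ occurrences of $z^{\pm1}$, for a given generator $z$.
\end{proposition}

\begin{proof}
We may suppose that $z$ is the last generator. We use Section \ref{wordsection} with $R = r+1$. Let $w$ be a relation of least length for $D$, and let $F$ be the irreducible polynomial on $M_2^r$ which defines $D$. Consider
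\begin{equation}\label{line}
F\big(a_1, \ldots, a_{r-1},\ a_r\,u(t)\,a_{r+1}\big) \in K[t].
\end{equation}
Suppose that this polynomial is constant in $t$. Since the $a_i$ are generic, $F$ is then invariant under right multiplication of $z$ by all conjugates of the matrices $u(t)$. These generate $SL_2$, which contradicts Lemma \ref{depends}. So Equation \ref{line} has a root $t_0 \in K$. As $F$ divides the polynomials in Equation \ref{three}, the word $w$ is scalar at the corresponding point.

Replace $z$ in $w$ by the product of the $r$-th and $(r+1)$-st letters of $\AA$. We get a cyclically reduced word of length $n = \ell + m \leq 2\ell$, which determines $w$. We have shown that this word is degenerate for a pattern of weight $m$. There are at most $3^n$ patterns, so the bound follows from Proposition \ref{degenerate}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{count}]
Let $j$ be the number of distinct generators in a minimal relation of length $\ell$. One of them occurs $m \leq \ell/j$ times. Note that $2r + 2 \leq r^3$. If $j \geq \ell/4$ then $(2r+2)^{7m} \leq r^{84}$. If $j \geq \log r$ then $(2r+2)^{7m} \leq e^{21\ell}$. In both cases we obtain the required bound by summing Proposition \ref{rare} over the at most $r\ell$ choices of $z$ and $m$.

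The remaining words have $j < \ell/4$ and $j < \log r$. There are at most $r^j(2j)^\ell$ words of length $\ell$ with $j$ distinct generators. Since $\log r \leq 4r^{1/4}$, the total number of remaining words is at most $\ell\, r^{\ell/4}(2\log r)^\ell \leq \ell\, 8^\ell r^{\ell/2}$.
\end{proof}

\begin{remark}\label{sharp}
Let $v$ run over the reduced words of length $k$ in the generators other than $z$. The equations $\tr(zv) = 0$ define at least $(2r-3)^k$ distinct prime divisors, and each has the relation $(zv)^2$ of length $2k+2$. A word of length $\ell$ is a relation for at most $\ell$ prime divisors. Hence the exponent $\ell/2$ in Theorem \ref{count} cannot be replaced by a smaller multiple of $\ell$.
\end{remark}

\section{The girth of random Cayley graphs}\label{girthsection}

In this section $p$ is an odd prime, $\Bbbk = \bar\F_p$, and $G$ is $PSL_2(\F_p)$ or $PGL_2(\F_p)$. The girth of a tuple in $SL_2(\F_p)$ is at least the girth of its image in $PSL_2(\F_p)$, so these two groups suffice for Theorem \ref{main}.

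We use the following standard estimate. An affine algebraic set over $\bar\F_p$ of pure dimension $k$ and degree $b$ has at most $bp^k$ points with coordinates in $\F_p$, see \cite{LR}. So the zeros of a nonzero polynomial of degree at most $L$ have density at most $L/p$. By B\'ezout's theorem, the common zeros of two coprime polynomials of degree at most $L$ have density at most $L^2/p^2$.

A uniform element of $G$ is the image of a uniform matrix whose determinant is nonzero (for $PGL_2$) or a nonzero square (for $PSL_2$). These matrices make up at least a quarter of $M_2(\F_p)$. Hence the probability of an event which depends on $j$ generators is at most $4^j$ times the density of the corresponding set of matrices. In particular, a nontrivial reduced word $w$ of length at most $L$ satisfies
\begin{equation}\label{single}
\Prob(w(\vec g) = 1) \leq 4^{\min(r, L)}L/p.
\end{equation}

\subsection{The lower bound}

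\begin{proposition}\label{lower}
For all $r \geq 2$ and all integers $L \geq 1$,
\begin{equation}
\Prob(\girth(\vec g) \leq L) \leq (C_2d)^{L/2 + C_2}/p.
\end{equation}
\end{proposition}

\begin{proof}
We may assume that the right side is less than $1$. For $C_2$ large this implies $L < p$. Let $w$ be a nontrivial reduced word of length at most $L$. Write the three polynomials in Equation \ref{three} as $HF_1, HF_2, HF_3$, where $H$ is their greatest common divisor and $F_1 \neq 0$. A general linear combination of $F_2$ and $F_3$ over $\Bbbk$ is coprime to $F_1$. So the common zeros of the $F_i$ have density at most $L^2/p^2$.

Any other invertible point of $V_w$ is a zero of $H$. It lies on a non-free divisor, so it satisfies a minimal relation of length at most $L$. There are at most $2d^L$ words $w$. By Theorem \ref{count} and Equation \ref{single},
\begin{equation}
\Prob(\girth(\vec g) \leq L) \ \leq \ 2d^L\cdot\frac{4^LL^2}{p^2} \ + \ L\,r^C(Cr)^{L/2}\cdot\frac{4^LL}{p}.
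\end{equation}
For $C_2$ large, the number $y = (C_2d)^{L/2 + C_2}/p < 1$ bounds this sum, since the first term is at most $y^2/2$ and the second is at most $y/2$.
\end{proof}

To deduce the lower bound in Theorem \ref{main}, put $x = \log p/\log(4C_2d)$ and $L = \lfloor 2x - 2C_2 - 2\rfloor$. There is nothing to prove if $L < 1$. Otherwise, since $(C_2d)^x = 4^{-x}p$, Proposition \ref{lower} gives $\Prob(\girth(\vec g) \leq L) \leq 4^{-x}/(C_2d)$. This tends to $0$, because $\max(x, d) \to \infty$ as $p \to \infty$.

\subsection{The upper bound}

We find a short word whose value is an involution, using the second moment method. The involutions of $G$ are its elements of trace $0$. Their proportion in $G$ is $\pi = (1 + O(1/p))/p$. The centralizer of a nontrivial element of $G$ has order at most $2(p+1)$.

\begin{lemma}\label{involution}
Let $S \subset G$ satisfy $|S|^2/p \to \infty$, and let $y, z$ be independent uniform elements of $G$. With probability tending to $1$, the element $zbyb'$ is an involution for some $b, b' \in S$.
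\end{lemma}

\begin{proof}
Let $Y$ be the number of such pairs $(b, b')$, so that $\mathbb{E}Y = \pi|S|^2 \to \infty$. Consider two different pairs $(b_1, b_1')$ and $(b_2, b_2')$. The element $x = zb_1yb_1'$ is uniform and independent of $y$. We have $zb_2yb_2' = xh$, where $h$ depends only on $y$ and is conjugate to
\begin{equation}
y^{-1}vyv', \qquad v = b_1^{-1}b_2, \quad v' = b_2'(b_1')^{-1}.
\end{equation}

Fix $h \neq 1$. The equations $\tr x = \tr xh = 0$ define a projective line, so they have at most $p+1$ solutions in $G$. If $(\tr h)^2 \neq 4\det h$, then the determinant is a nondegenerate quadratic form on this line, and $p/2 + O(1)$ of the solutions lie in $PSL_2(\F_p)$. So for either group, $x$ and $xh$ are both involutions with probability $O(1/p^2)$. If $(\tr h)^2 \neq 4 \det h$, this probability is at most $(1 + O(1/p))\pi^2$.

If exactly one of $v, v'$ is trivial, then $h \neq 1$ for every $y$. There are at most $2|S|^3$ choices of two pairs of this kind. Now suppose that $v$ and $v'$ are both nontrivial. The bound on centralizers shows that $h = 1$ with probability $O(1/p^2)$, and in that event $x$ is an involution with probability $\pi$. Since $GL_2(\Bbbk)$ acts irreducibly on traceless matrices, $\tr(y^{-1}vyv')$ is a nonconstant function of $y$. Hence $(\tr h)^2 = 4\det h$ is a nontrivial equation of degree $4$ in the entries of $y$, and it holds with probability $O(1/p)$. Averaging over $y$, both elements are involutions with probability at most $(1 + O(1/p))\pi^2$. Therefore
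\begin{equation}
\mathrm{Var}\,Y \ \leq \ \mathbb{E}Y + O(|S|^3/p^2) + O(|S|^4/p^3) \ = \ o\big((\mathbb{E}Y)^2\big),
\end{equation}
and the lemma follows from Chebyshev's inequality.
\end{proof}

We can now finish the proof of Theorem \ref{main}. Put $n = \lceil \sqrt p\,\log p\rceil$ and $k = \lceil \log n/\log(d-5)\rceil$. Choose $n$ distinct reduced words of length $k$ in the first $r - 2$ generators. We have $4^{\min(r, 2k)} = O(\sqrt n)$. Indeed, this is clear if $d - 5 \leq 256$, and otherwise $16^k \leq 16\sqrt n$. By Equation \ref{single}, the expected number of pairs of our words with the same value in $G$ is
\begin{equation}
O(n^{5/2}k/p) = o(n).
\end{equation}
By Markov's inequality, the set $S$ of their values has at least $n/2$ elements with probability tending to $1$.

Condition on the first $r-2$ generators, and apply Lemma \ref{involution} with $y = g_{r-1}$ and $z = g_r$. With probability tending to $1$ we obtain a relation $(zbyb')^2 = 1$, where $b$ and $b'$ are two of the chosen words. This is a reduced word of length $4k + 4$. For large $p$ we conclude that
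\begin{equation}
\girth(\vec g) \ \leq \ 4k + 4 \ \leq \ \frac{2\log p + 5\log\log p}{\log(d-5)} + 8.
\end{equation}

\begin{thebibliography}{GHSSV}

\bibitem[BG]{BG} J. Bourgain and A. Gamburd, \emph{Uniform expansion bounds for Cayley graphs of $SL_2(\F_p)$}, Ann. of Math. (2) \textbf{167} (2008), 625--642.

\bibitem[BrG]{BrG} E. Breuillard and I. Glazer, \emph{Word maps and random words}, arXiv:2502.00417.

\bibitem[CS]{CS} M. Culler and P. B. Shalen, \emph{Varieties of group representations and splittings of $3$-manifolds}, Ann. of Math. (2) \textbf{117} (1983), 109--146.

\bibitem[E]{E} S. Eberhard, \emph{The trivial lower bound for the girth of $S_n$}, arXiv:1706.09972.

\bibitem[GHSSV]{GHSSV} A. Gamburd, S. Hoory, M. Shahshahani, A. Shalev and B. Vir\'ag, \emph{On the girth of random Cayley graphs}, Random Structures Algorithms \textbf{35} (2009), 100--117.

\bibitem[LR]{LR} G. Lachaud and R. Rolland, \emph{On the number of points of algebraic sets over finite fields}, J. Pure Appl. Algebra \textbf{219} (2015), 5117--5136.

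\bibitem[LS]{LS} M. W. Liebeck and A. Shalev, \emph{Girth, words and diameter}, Bull. Lond. Math. Soc. \textbf{51} (2019), 539--546.

\bibitem[LPS]{LPS} A. Lubotzky, R. Phillips and P. Sarnak, \emph{Ramanujan graphs}, Combinatorica \textbf{8} (1988), 261--277.

\bibitem[Man]{Man} C. Manon, \emph{Compactifications of character varieties and skein relations on conformal blocks}, arXiv:1401.8249.

\bibitem[Mar]{Mar} G. A. Margulis, \emph{Explicit constructions of graphs without short cycles and low density codes}, Combinatorica \textbf{2} (1982), 71--78.

\bibitem[St]{St} J. R. Stallings, \emph{Topology of finite graphs}, Invent. Math. \textbf{71} (1983), 551--565.

\end{thebibliography}

\end{document}
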